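# Sharp Strichartz and spectral cluster exponents on manifolds with boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet wave equation on an arbitrary smooth compact $d$-dimensional manifold with boundary. Up to an arbitrarily small loss of derivatives, we prove every Euclidean Strichartz estimate when $d\ge5$, every sharp admissible estimate not excluded by known counterexamples when $d=3,4$, and the optimal range when $d=2$. With the same loss, we prove the optimal $L^r$ bounds for spectral clusters in all dimensions, as proposed by Smith and Sogge.

## 1. Results

Let $M$ be a smooth compact Riemannian manifold of dimension $d\ge2$ with smooth boundary. Let $\Delta$ be the Dirichlet Laplacian defined by the metric and a smooth positive density. For $r\in[2,\infty]$ put
$$p=\tfrac12-\tfrac1r .$$
A pair $(q,r)$ with $q\ge2$ is *admissible* if $2/q\le(d-1)p$, and *sharp* if equality holds. The Strichartz estimate is
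$$\|e^{it\sqrt{-\Delta}}f\|_{L^q([0,1];L^r(M))}\le C\lambda^{dp-1/q}\|f\|_2 ,\tag{1.1}$$
for $f$ spectrally supported where $\sqrt{-\Delta}\sim\lambda\ge1$. Without boundary it holds for all admissible pairs except $(d,q,r)=(3,2,\infty)$.

**Previous results.**

- For general $M$, Blair, Smith and Sogge [BSS] proved (1.1) when $3/q\le(d-1)p$ for $d\le4$, and when $1/q\le p$ for $d\ge4$ (with $q>2$, $r<\infty$). They asked for the sharp range.
- For strictly convex boundaries, the dispersive estimate loses exactly $1/4$ in its exponent. Ivanovici, Lebeau and Planchon proved this for the Friedlander model [ILP1], and with Lascar in general [ILLP]. The best range for (1.1) when $d\ge3$ was $1/q<(\frac{d-1}2-\frac14+\frac1{4d})p$ [ILLP]; see [IS] for Neumann conditions. For the two-dimensional Friedlander model it was $1/q\le\frac7{18}p$ [ILP2].
- In strictly convex domains, (1.1) fails by a power of $\lambda$ for sharp pairs with $r>4$ [I1, I2]. In the two-dimensional Friedlander model it fails by a power when $1/q>\frac25p$ [ILP3].
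- Smith and Sogge [SS] proved the optimal spectral cluster bounds for $d=2$, for $d=3$ and $r\ge5$, and for $d\ge4$ and $r\ge4$. They stated the expected bounds in the remaining cases [SS, (1.8), (1.9)] and left them open.

The following two theorems assume nothing about the curvature of $\partial M$.

**Theorem 1.** *For every $\varepsilon>0$, estimate (1.1) holds with $C=C_\varepsilon\lambda^\varepsilon$ in each of these cases:*

1. *$d=2$ and $1/q\le\frac25p$;*
2. *$d=3,4$ and $(q,r)$ is admissible with $q\ge8/(d-1)$, which includes all sharp pairs with $r\le4$;*
3. *$d\ge5$ and $(q,r)$ is any admissible pair.*

**Theorem 2.** *Let $d\ge3$ and $r_d=\frac{6d+4}{3d-4}$. For every $\varepsilon>0$ and $\lambda\ge1$,*
$$\|\mathbf 1_{[\lambda,\lambda+1]}(\sqrt{-\Delta})\|_{L^2\to L^r}\le C_\varepsilon\lambda^\varepsilon\begin{cases}\lambda^{(\frac{d-2}2+\frac23)p},&2\le r\le r_d,\\ \lambda^{dp-\frac12},&r_d\le r\le\infty.\end{cases}$$

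**Corollary 3.** *Let $\partial M$ be strictly convex and $\Delta$ the Laplace–Beltrami operator. Then (1.1) holds without $\varepsilon$ if $d=2$ and $1/q<\frac25p$, or if $d\ge3$, $2/q<(d-1)p$ and $q>\max(2,\frac8{d-1})$.*

By the counterexamples above, the range in case 1 and the set of sharp pairs in case 2 cannot be enlarged. Whispering gallery modes show that the exponents in Theorem 2 are optimal [SS]. We do not remove $\varepsilon$ in general, determine the exact loss for $r>4$ when $d=3,4$, or treat Neumann conditions.

**Method.** There are two main ideas. First, an induction on scales reduces an arbitrary boundary to the strictly convex case. Second, a ray of incidence angle $\theta$ spends a fraction $\sigma/\theta$ of its time at angle $\sigma$ to its caustic, while dispersion at that angle loses a factor $\theta/\sigma$. These effects cancel at $r=4$.

We borrow the Airy ansatz of Ludwig and Melrose–Taylor in the form used in [ILLP], and the Airy–Poisson formula of [ILP2, ILP3]. Dyadic decomposition in the normal frequency comes from [SS], and was combined with local smoothing for concave boundaries in [Bl]. The use of a large fixed ratio of scales follows [BG], and the iteration of decoupling follows [PS, BHS].

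## 2. Set-up

### 2.1 Three norms

Put $n=d-2$. We treat three norms $\mathcal X$, each with an exponent $\beta$.

- **(A)** $d\ge3$ and $\mathcal X=L^q_tL^r$, where $(q,r)$ is sharp and $q=\max(2,\frac8{d-1})$. Then $2\le q\le r\le4$, and $2\beta=(d+1)p$.
- **(B)** $d=2$, $\mathcal X=L^5_tL^\infty$ and $\beta=4/5$.
- **(C)** $d\ge3$ and $\mathcal X=L^r(M;L^2_t)$ with $r=r_d$. Then $2/r=(n+\frac23)p$, and $2\beta=(n+\frac43)p$.

We choose, in this order, a small $\varepsilon$, an integer $m\ge1/\varepsilon$, a large $K$, and a small $\varepsilon_0$. A constant $C$ in an exponent depends only on $d$.

Let $\|f\|_2=1$, with $h_0\sqrt{-\Delta}\in[1,1+\varepsilon_0]$ on the spectral support of $f$, and let $u=e^{-it\sqrt{-\Delta}}f$. We shall prove, for small $h_0$, that
$$\|u\|_{\mathcal X([0,1]\times M)}\le C_\varepsilon h_0^{-\beta-C\varepsilon}.\tag{2.1}$$
Theorem 1 follows by summing over spectral windows, interpolating with the energy estimate, and Sobolev embedding. A spectral cluster can be written as $\int_0^1e^{it(\lambda-\sqrt{-\Delta})}f\,dt$ with $f$ of comparable norm. So case (C) gives Theorem 2 at $r_d$. The rest follows by interpolation with $r=2$ and with the bound at $r=\infty$ from [SS].

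We use standard semiclassical calculus freely. We also use the decoupling theorem of Bourgain and Demeter [BD]. Let $\Sigma\subset\mathbb R^{k+1}$ be a compact hypersurface with definite second fundamental form. Suppose the $v_j$ have Fourier supports in $O(\alpha'^2)$-neighbourhoods of boundedly overlapping $\alpha'$-caps inside one $\alpha$-cap of $\Sigma$. Then, for $r\ge2$,
$$\Big\|\sum v_j\Big\|_r\lesssim(\alpha/\alpha')^{(kp-2/r)_++\varepsilon}\Big(\sum\|v_j\|_r^2\Big)^{1/2}.\tag{2.2}$$
By Minkowski's and Khintchine's inequalities, the functions may depend on further variables or take values in a Hilbert space.

**Lemma 1.** *Let $\varphi$ be real with $|\varphi^{(m)}|\lesssim1$, and let $0<\alpha\le1$. A bounded interval splits into $O(\alpha^{-1/m})$ intervals of length at most $\alpha^{1/m}$, on each of which $\varphi\ge\alpha$, or $\varphi\le-\alpha$, or $|\varphi|\le3\alpha$. If $|I|\le\alpha^{1/m}$ and $|\varphi|\lesssim\alpha$ on $I$, then $|\varphi|+|I||\varphi'|\lesssim\alpha$ on $100I$.*

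*Proof.* On intervals of length $c\alpha^{1/m}$, the function $\varphi$ is within $\alpha$ of a Taylor polynomial of degree less than $m$. Cut where this polynomial crosses $\pm2\alpha$. The last claim follows from Taylor's formula and the equivalence of norms on polynomials. ∎

### 2.2 Boxes

Take boundary normal coordinates whose tangential part consists of Fermi coordinates along a geodesic $\Gamma$ of $\partial M$. Given $t_0$ and $\ell,\delta>0$, write the distance to the boundary as $\ell\delta x$, the coordinate along $\Gamma$ as $\ell z$, and the transversal coordinates as $\ell\delta y\in\mathbb R^n$. Put
$$t=t_0+\ell z-\ell\delta^2s,\qquad h=h_0/(\ell\delta^2).$$
We call this coordinate system a *box* $B$. Write $X=(x,z,y)$ and $w=(z,y,s)$. The $h$-frequencies dual to $(x,z,y,s)$ are $(\xi,\nu,\eta,\tau)$.

Let $u_B$ be $u$ times the positive factor for which $|u_B|^2dX\,ds=\ell^{-1}|u|^2d\mathrm{vol}\,dt$. Its spectrum lies in $\tau\in[1,1+\varepsilon_0]$, and
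$$Pu_B=0,\qquad u_B|_{x=0}=0,\qquad P=(hD_x)^2+\mathbf R .$$
Here $\mathbf R$ is a formally self-adjoint second-order operator in $hD_w$, with coefficients independent of $s$.

Let $\kappa_\Gamma$ be twice the second fundamental form evaluated on $\dot\Gamma$, and put $\kappa(z)=(\ell/\delta)\kappa_\Gamma(\ell z)$. Call $B$ *normalized* if
$$\ell,\delta\le\varepsilon_0,\qquad \ell^{m+1}\le\delta,\qquad|\kappa|\le1\ \text{on }[-10,10].$$
The second condition bounds all derivatives of $\kappa$ of order at least $m$. The third then bounds the others by interpolation. In Fermi coordinates the metric of $\partial M$ is Euclidean up to terms quadratic in the distance to $\Gamma$. Hence the principal symbol of $\mathbf R$ is
$$R=2\nu\tau+|\eta|^2+x\kappa(z)\tau^2+O_{C^\infty}(\ell+\delta).\tag{2.3}$$
Thus the operators of all normalized boxes form a bounded family in $C^\infty$. All estimates below are uniform on this family.

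Let $U(j)$ be the set where $0\le x\le j$, $|z|,|y|,|s|,|\eta|\le j$, $|\nu|\le j^2$, and $\tau$ is near $1$. Fix tangential $h$-pseudodifferential cutoffs $A$ and $\tilde A$. They equal $1$ near $U(1)$ and $U(4)$, and are supported in $U(2)$ and $U(5)$, respectively. The *mass* of $B$ is
$$m_B=\|\tilde Au_B\|_2^2 .$$
We only use boxes with $h_0\le h\lesssim h_0^\varepsilon$. So $u_B$ is polynomially bounded in $1/h$, and terms of size $O(h^\infty)$ are $O(h_0^\infty)$. We call such terms *negligible* and omit them. We write $Y\lessapprox Z$ for $Y\lesssim h^{-C\varepsilon}Z$.

### 2.3 The norm on a box

In cases (B) and (C), let $\|\cdot\|_B$ be the norm $\mathcal X$ in box coordinates. This is $L^5_{\tilde t}L^\infty$ with $\tilde t=z-\delta^2s$, or $L^r_XL^2_s$. Denote its dual norm by $\|\cdot\|_*$.

In case (A) the induction needs a stronger norm. We define $\|\cdot\|_B$ as the dual of
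$$\|F\|_*^2=\sum_{T}T^{2/r-2/q}\sum_{Q}\|F\|^2_{L^{r'}(\{w\in Q\})}.\tag{2.4}$$
Here $T\in[h^{1-\varepsilon},1]$ is dyadic, and $Q$ runs over a tiling of $w$-space by cubes of side $T$. Hölder's inequality in $\tilde t$ gives $\|F\|_*\lessapprox\|F\|_{L^{q'}_{\tilde t}L^{r'}}$. Hence $\|v\|_{L^q_{\tilde t}L^r}\lessapprox\|v\|_B$.

In all three cases, tangential cutoffs are bounded for $\|\cdot\|_B$. Also $\sum\|1_IF\|_*^2\le\|F\|_*^2$ for disjoint $z$-intervals $I$. A *Whitney pair of size $T$* is a pair of $z$-intervals of length $T$ at distance comparable to $T$. For any operator $V$ on a Hilbert space, the Whitney decomposition gives
$$\|V\|^2\lesssim\sup_{|I|=T_0}\|1_IV\|^2+\sum_{T\ge T_0\text{ dyadic}}\ \sup_{(I_1,I_2)\text{ of size }T}\|1_{I_1}VV^*1_{I_2}\|.\tag{2.5}$$

Put $D_T=(hT)^{-(d-1)/2}$. In case (A), an operator $W$ has norm $\lessapprox h^{-2\beta}$ from $\|\cdot\|_*$ to $\|\cdot\|_B$ if its kernel is negligible for $|w_1-w_2|\gg T$ and, for some $\alpha\lesssim1$,
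$$\|W\|_{1\to\infty}\lessapprox\alpha^{-1}h^{-1}D_T,\qquad\|W\|_{2\to2}\lessapprox\alpha T.\tag{2.6}$$
Indeed, interpolation gives $\|W\|_{r'\to r}\lessapprox h^{-2\beta}T^{2/r-2/q}\alpha^{4/r-1}$, and $r\le4$.

If $W$ commutes with translations in $s$, write $W_\tau$ for its action at frequency $\tau$. In case (C), the norm of $W$ is at most $\sup_\tau\|W_\tau\|_{r'\to r}$, by Plancherel and Minkowski. It is therefore $\lessapprox h^{-2\beta}$ if
$$\|W_\tau\|_{1\to\infty}\lessapprox h^{-2/3}(hT)^{-n/2},\qquad\|W_\tau\|_{2\to2}\lessapprox T.\tag{2.7}$$

**Lemma 2 (free waves).** *Extend $P$ smoothly to $x<0$. If $v$ is microlocalized in a fixed compact set with $\tau$ near $1$, and $h^{1/2}\le L\le1$, then*
$$\|v\|_B\lessapprox h^{-\beta}\big(L^{-1/2}\|v\|_2+L^{1/2}h^{-1}\|Pv\|_2\big).$$
*For $d=2$ this also holds in $L^4_{\tilde t}L^\infty$, with $3/4$ in place of $\beta$.*

*Proof.* This is the classical argument; see [KTZ]. Microlocally, $P$ is an elliptic multiple of an evolution operator in $z$. At $z$-separation $T\ge h$, stationary phase bounds the kernel of the propagator by $CD_T$ at fixed $\tau$, hence by $Ch^{-1}D_T$ in all variables. The kernel is negligible for $|w_1-w_2|\gg T+h^{1-\varepsilon}$.

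The homogeneous estimates follow from (2.5) and interpolation, or from the Hardy–Littlewood–Sobolev inequality if $d=2$. Now cut $v$ smoothly into $z$-intervals of length $L$, apply Duhamel's formula on each, and sum in $\ell^2$. ∎

The following proposition is the main local estimate.

**Proposition 3.** *Fix $c>0$. Let $A'$ range over a bounded family of tangential cutoffs supported in $U(2)$. Suppose $\partial_xR\ge c$ at all points of the microsupport of $A'$ where $x+|R|\le c$. Then $\|A'u_B\|_B\lessapprox h^{-\beta}m_B^{1/2}$.*

The part of $A'$ where $x+|R|\ge h^{2\varepsilon}$ is classical.

- Where $x\ge h^{4\varepsilon}$, apply Lemma 2 to cutoffs of $u_B$.
- Where $x\lesssim h^{4\varepsilon}$ and $R>0$, the boundary problem is elliptic and $u_B$ is negligible.
- Where $x\lesssim h^{4\varepsilon}$ and $R<0$, the usual factorization splits $u_B$ into an incoming and an outgoing wave. These solve first-order equations in $x$, which extend them across $x=0$. Then Lemma 2 applies.

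All symbols here lose at most $h^{-C\varepsilon}$ per derivative, so the total cost is $h^{-C\varepsilon}$. Sections 4–6 treat the remaining part.

## 3. Induction on scales

We now deduce (2.1) from Proposition 3. In this section, constants written $C$ or implicit in $\lesssim$ are independent of $K$.

### 3.1 The children of a box

Let $B$ be normalized. Apply Lemma 1 to $\kappa$ on $[-3,3]$ with $\alpha=1/K$. The intervals where $\kappa\ge1/K$ are left to Proposition 3. We cover the others by two families of intervals $I$. Each has a centre $z_0$, a length $\ell'$, and an associated number $\delta'$.

- **Flat intervals.** Take the $O(K^{1/m})$ intervals where $|\kappa|\le3/K$, enlarged if necessary to length $1/K$. Put $\delta'=1/K$. Then $|\kappa|\lesssim1/K$ on $100I$.
- **Concave intervals.** Put $\delta'=K^{-3}$. Cover the union of the intervals where $\kappa\le-1/K$ by intervals with $\ell'=\delta'/(2|\kappa(z_0)|)$, so that the $20I$ have bounded overlap. Then $\ell'\le K^{-2}$, and $\kappa=\kappa(z_0)(1+O(1/K))$ on $100I$.

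Given $I$ and $(y_0,\eta_0,s_0)$, let $B'$ be the box with parameters $\ell\ell'$ and $\delta\delta'$, centred at $(z_0,y_0,s_0)$, along the boundary geodesic with $dy/dz=\eta_0$ there. Its coordinates are $x'=x/(\ell'\delta')$ and
$$z'=\frac{z-z_0}{\ell'},\quad y'=\frac{y-y_0-\eta_0(z-z_0)}{\ell'\delta'},\quad s'=\frac{s-s_0+\eta_0\cdot(y-y_0)-\frac12|\eta_0|^2(z-z_0)}{\ell'\delta'^2},\tag{3.1}$$
with errors $O_{C^\infty}(\varepsilon_0)$ in the numerators.

To check (3.1), dilate $\partial M$ by $1/\ell$ and expand the change of Fermi coordinates in the small quantities $\delta y,\delta y_0,\delta\eta_0$. The longitudinal coordinate has no linear term, by the first variation of length. The leading coefficients are the Euclidean ones up to $O(\ell)$. Since $\varepsilon_0$ is chosen after $K$, the errors remain small after division by the denominators.

Each $B'$ is normalized. Indeed, $\ell'^{m+1}\le\delta'$, and its curvature function is $(\ell'/\delta')(\kappa+O(\varepsilon_0))$, which is at most $1$ in absolute value. Its parameter is $h'=h/(\ell'\delta'^2)$, where $\delta'/2\le\ell'\le1$.

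For each $I$, let $\eta_0$ run over a grid $\{\eta_j\}$ of spacing $c\delta'$. For each $j$, choose $(y_0,s_0)$ so that the boxes cover $\{x=0,\ z\in I\}$ with bounded overlap. Those that meet $U(2)$ in phase space are the *children* of $B$.

Put $\Pi_{B'}=\psi_j(hD_z,hD_y)\chi_{B'}$. Here $\psi_j$ is a bump function adapted to the plate
$$|\eta-\eta_j|\le\delta'/2,\qquad|2\nu+|\eta|^2|\le\delta'^2/2 .$$
For each $j$, the functions $\chi_{B'}$ belong to a partition of unity subordinate to the children in direction $\eta_j$. We arrange that the symbol of $\sum\Pi_{B'}$ equals $1$ near those points of $U(2)\cap\{x=R=0\}$ that lie over flat or concave intervals. Then $\Pi_{B'}$ is microsupported in the set $U(1)$ of $B'$. Moreover, Proposition 3 applies to $A(1-\sum\Pi_{B'})$, with constants depending on $K$.

**Lemma 4.** *We have $\sum_{B'}m_{B'}\le CK^{1/m}m_B+O(h^\infty)$.*

*Proof.* Fix $N$. It suffices to prove the bound along any sequence $h\to0$ for which the coefficients and cutoffs converge. We may assume that $u_B/(m_B+h^N)^{1/2}$, extended by zero, has a semiclassical measure $\mathfrak n$ over $U(4)$; see [GL]. This measure has bounded mass and is supported on $\xi^2+R=0$.

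For tangential operators $B_0,B_1$, Green's formula gives
$$\big\langle\tfrac ih[P,B_0+B_1hD_x]u_B,u_B\big\rangle=-\langle B_1g,g\rangle_{x=0},\qquad g=h\partial_xu_B|_{x=0}.\tag{3.2}$$
Let $H$ be the Hamilton field of $\xi^2+R$. It follows that $\int H(b_0+b_1\xi)\,d\mathfrak n\le0$ for real tangential symbols supported in $U(4)$ with $b_1\ge0$.

Fix a cutoff $a$ equal to $1$ on $U(3)$ and supported in $U(4)$. Take $b_1=0$ and $b_0=a^2\int^z\varphi$ with $\varphi\ge0$. Since $Hz\ge1$, we get
$$\int a^2\varphi(z)\,d\mathfrak n\lesssim\|\varphi\|_{L^1}.\tag{3.3}$$

Next choose $0\le\chi(z)\le1$, equal to $1$ on $20I$ for every concave $I$, supported where $\kappa\le-1/(2K)$, and with $\|\chi'\|_{L^1}\lesssim K^{1/m}$. Take $b_0=0$ and $b_1=a^2\chi\,(\delta'^4+R^2)^{-1/4}$, with $\delta'=K^{-3}$. On the characteristic set,
$$b_1\xi=a^2\chi\,\vartheta(\xi/\delta'),\qquad\vartheta(v)=v(1+v^4)^{-1/4}.$$
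The function $\vartheta$ is bounded and $\vartheta'>0$. On the support of $a\chi$ we have $H\xi=-\partial_xR\ge|\kappa|/2$. Using (3.3) for the term containing $\chi'$, we obtain
$$\int_{|R|\le C\delta'^2}a^2\chi\,\frac{|\kappa|}{\delta'}\,d\mathfrak n\lesssim K^{1/m}.\tag{3.4}$$

By (3.1), $\sum m_{B'}$ is a quadratic form in $u_B$ whose symbol is at most
$$Ca^2\sum_I|I|^{-1}1_{20I}(z)\,1_{|R|\le C\delta'^2}.$$
Apply (3.3) to each flat interval. Apply (3.4) to all the concave intervals together, using $|I|^{-1}\sim|\kappa|/\delta'$. ∎

Put $M_B=h^\beta\|Au_B\|_B$.

**Lemma 5.** *We have $h^\beta\|\sum\Pi_{B'}u_B\|_B\le CK^{C\varepsilon}(\sum M_{B'}^2)^{1/2}+O(h^\infty)$.*

*Proof.* Treat the two families separately. We have $|u_B|^2\sim\ell'^{-d}\delta'^{-d-1}|u_{B'}|^2$. If $M_{B'}$ is recomputed using $h$, $u_B$, and the lengths and measures of $B$, it is multiplied by $1$, $\delta'^{1/10}$ or $\delta'^{p/3}$ in the three cases. These factors are at most $1$, so we may work in the coordinates of $B$.

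For fixed $j$, the partition $\chi_{B'}$ gives $\ell^2$ summation over the children. In case (B) there is only one $j$. In case (C) the sum over $j$ is handled by the Hilbert-valued form of (2.2) with $k=n$, since $np\le2/r$.

In case (A) we argue by duality. Put $F_j=\psi_j(hD)F$. A cube of a child becomes a plank $\mathcal T$ of some $z$-length $T$, with width $\delta'T$ in $y$ about a line of slope $\eta_j$. Any piece of $\mathcal T$ of $z$-length $S\ge\delta'T$ has diameter $O(S)$. Also $\delta'T\ge\delta'\ell'h'^{1-\varepsilon}\ge h^{1-\varepsilon}$, so the multipliers below are local at this scale up to negligible errors. It suffices to show, for each $T$, that
$$T^{\frac2r-\frac2q}\sum_{B',\mathcal T}\|\chi_{B'}F_j\|^2_{L^{r'}(\mathcal T)}\lesssim\delta'^{-2\varepsilon}\sum_{\delta'T\le S\le T}S^{\frac2r-\frac2q}\sum_{Q\text{ of side }S}\|F\|^2_{L^{r'}(Q)},\tag{3.5}$$
with $S$ dyadic. Summing over $T$ then costs only $\log K$.

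Write $\mathcal T_I=\mathcal T\cap\{z\in I\}$. A Whitney decomposition of $G\otimes G$ gives
$$\|G\|^2_{L^{r'}(\mathcal T)}\le\sum_S\sum_{(I_1,I_2)}\|G\|_{L^{r'}(\mathcal T_{I_1})}\|G\|_{L^{r'}(\mathcal T_{I_2})},$$
where equal and adjacent intervals are included at the smallest scale $S\sim\delta'T$.

Fix $S,I_1,I_2$ and a cube $Q$ of side $CS$ from a boundedly overlapping family. Consider the planks with $\mathcal T_{I_1}\cup\mathcal T_{I_2}\subset Q$. We may replace $F$ by $1_{2Q}F$.

Group the directions $\eta_j$ into caps $J$ of size $\delta'T/S$. Let $F_J$ be a smooth Fourier projection of $F$ onto the corresponding larger plate. For each $J$, cover the $(z,y)$-projection of $Q$ by boundedly overlapping tubes $\mathbb T$ of width $C\delta'T$ in direction $J$. Use Cauchy–Schwarz, the inclusion $\ell^{r'}\subset\ell^2$, and the dual form of (2.2) inside each $J$. Our planks then contribute at most
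$$C(T/S)^{2(dp-1)_++2\varepsilon}\sum_{J,\mathbb T}\|F_J\|_{L^{r'}(\mathbb T_{I_1})}\|F_J\|_{L^{r'}(\mathbb T_{I_2})},$$
after slightly enlarging the tubes and intervals. Here we used $np-2/r=dp-1$.

The last sum is $O(\|F\|_{r'}^2)$, by bilinear interpolation. For $r'=2$ this is Plancherel's theorem. For $r'=1$, the projections have uniformly integrable kernels, and two points over $I_1$ and $I_2$ lie together in only $O(1)$ tubes.

Finally, $(dp-1)_+\le1/q-1/r$, because $(q,r)$ is sharp and $2\le q\le r$. This proves (3.5). ∎

### 3.2 Proof of (2.1)

Choose $K$ so that the constants $C$ in Lemmas 4 and 5 are at most $K^\varepsilon$. Together with Proposition 3, these lemmas give
$$M_B\le C_Kh_0^{-C\varepsilon}m_B^{1/2}+K^{C\varepsilon}\Big(\sum_{B'}M_{B'}^2\Big)^{1/2},\qquad\sum_{B'}m_{B'}\le K^{2\varepsilon}m_B .$$

Cover the glancing set over $t\in[0,1]$ by finitely many normalized boxes with $\delta=\varepsilon_0$ and $\ell=c\varepsilon_0$. Away from the glancing set, (2.1) is classical. Iterate the two inequalities, and stop a branch when $h\ge h_0^\varepsilon$. At such a box, Sobolev embedding gives $M_B\lesssim h_0^{-C\varepsilon}m_B^{1/2}$.

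Each step multiplies $h$ by at least $K^2$, so every generation $j$ satisfies $K^{2j}\le h_0^{-1}$. The accumulated loss is therefore $h_0^{-C\varepsilon}$. There are at most $h_0^{-C}$ boxes, so negligible errors remain negligible. This proves (2.1), given Proposition 3.

## 4. Expansion in gallery modes

From now on constants may depend on $K$. We work near a glancing point with $\partial_xR\ge c$, translated to $w=0$. We call it the base point and shrink its neighbourhood as needed. Write $u$ for $u_B$ and $\hbar=h/\tau$. The letter $\eta$ now denotes the transversal frequency divided by $\tau$, and $\nabla'=\nabla_{z,y}$.

**Lemma 6.** *There are real functions $\phi$ and $\zeta=E-xe$ of $(X,E,\eta)$, and amplitudes $a_0,a_1$ depending also on $\hbar$, with uniform smooth bounds and*
$$e>0,\qquad a_0\ne0,\qquad a_1|_{x=0}=0,\qquad\phi|_{x=z=0}=y\cdot\eta,$$
*such that the following holds. Put $\Psi=\phi+b\zeta-b^3/3$ and*
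$$G=\frac1{2\pi\hbar^{1/3}}\int e^{i(s+\Psi)/\hbar}(a_0+ba_1)\,db=e^{i(s+\phi)/\hbar}\big[a_0\mathrm{Ai}+i\hbar^{1/3}a_1\mathrm{Ai}'\big](-\hbar^{-2/3}\zeta).$$
*Then $PG$ has the same form, with amplitudes $O((|x|+|E|+h)^\infty)$. Modulo such flat functions, $\phi_x|_{x=0}=0$, and $\Psi_x^2+R(X,\nabla'\Psi,1)$ is a multiple of $b^2-\zeta$. At the base point,*
$$\partial_z\partial_E\phi<0,\qquad\partial_z\partial_\eta^2\phi=-\mathrm{Id}+O(\varepsilon_0).\tag{4.1}$$

*Proof.* This is the formal part of the Melrose–Taylor construction. We include it to make the uniformity clear. Set $\tau=1$, and let $R_2$ be the quadratic part of $R$ in $(\nu,\eta)$. With $Y=\zeta_x^2+R_2(\nabla'\zeta)$, the eikonal equations are
$$\phi_x^2+R(X,\nabla'\phi)+\zeta Y=0,\qquad2\phi_x\zeta_x+\partial_{\nu,\eta}R(X,\nabla'\phi)\cdot\nabla'\zeta=0.$$
Expand $\phi$ and $\zeta$ in homogeneous polynomials $\phi^{(j)},\zeta^{(j)}$ in $(x,E)$, with $\zeta^{(1)}=E-e_0x$.

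In degree zero, $\phi^{(0)}$ solves the boundary eikonal equation and $\partial_x\phi^{(1)}=0$. Let $\mathcal L=\partial_{\nu,\eta}R(0,z,y,\nabla'\phi^{(0)})\cdot\nabla'$, a vector field transversal to $z=0$. In degree one the first equation gives $e_0^3=\partial_xR$ and $\mathcal L\partial_E\phi^{(1)}=-e_0^2$. With (2.3), this yields (4.1).

Let $j\ge2$. The second equation in degree $j-1$ determines $\partial_x\phi^{(j)}$. So $\phi^{(j)}$ is known up to a term $E^j\varphi_j(z,y,\eta)$. The first equation in degree $j$ reads
$$E^j\mathcal L\varphi_j+(e_0^2-2e_0\zeta^{(1)}\partial_x)\zeta^{(j)}=\text{known terms}.$$
The operator in brackets has eigenvectors $(\zeta^{(1)})^kE^{j-k}$ with eigenvalues $(1+2k)e_0^2$. Thus $\zeta^{(j)}$ equals a known polynomial minus $e_0^{-2}E^j\mathcal L\varphi_j$. The condition $\zeta^{(j)}|_{x=0}=0$ is then a transport equation for $\varphi_j$. We solve it with zero data at $z=0$.

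For the amplitudes, let $\mathcal L_0+b\mathcal L_1$ be the projection to $X$-space of the Hamilton field at $\nabla_X\Psi$. After integration by parts in $b$, each order in $\hbar$ gives equations
$$\mathcal L_0a_0+\zeta\mathcal L_1a_1+Ya_1+c_0a_0+\zeta c_1a_1=f_0,\qquad\mathcal L_1a_0+\mathcal L_0a_1+c_1a_0+c_0a_1=f_1,$$
with known $c_i,f_i$. The leading parts of $\mathcal L_1$ and $Y$ are $-2e_0\partial_x$ and $e_0^2$. So the same recursion applies, with $(a_0,a_1)$ in place of $(\phi,\zeta)$ and with $a_0=1$ at $x=z=0$.

All coefficients have uniform bounds, and Borel summation finishes the proof. ∎

Let $-\omega_k$ be the zeros of $\mathrm{Ai}$. Put $\rho_k=h^{2/3}\omega_k$ and $E_k=\hbar^{2/3}\omega_k$. Define the gallery modes
$$U_kc=\frac{(2\pi h)^{-(d-1)/2}}{h^{1/3}\mathrm{Ai}'(-\omega_k)}\int G|_{E=E_k}\,c(\eta,\tau)\,d\eta\,d\tau .$$
They vanish at $x=0$. If $\rho_k\le h^\varepsilon$, then $PU_kc$ is negligible for $x\ge0$.

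**Lemma 7.** *Microlocally near the base point, in the region $x+|R|\le4h^{2\varepsilon}$,*
$$u=\sum_{\rho_k\le h^\varepsilon}U_kc_k+O(h^\infty),\qquad\sum\|c_k\|_2^2\lesssim m_B .$$

*Proof.* Use the frequency variables $(\rho,\eta,\tau)$, where $\rho=\tau^{2/3}E$. Let $v$ be dual to $\rho$, and $v'$ dual to $(\eta,\tau)$. Put
$$\mathcal Gf=(2\pi h)^{-d/2}\int G\hat f\,d\rho\,d\eta\,d\tau,\qquad\mathsf A(\rho)=\mathrm{Ai}(-h^{-2/3}\rho).$$
Then
$$\mathcal Gf|_{x=0}=J\mathsf A(hD_v)f,\qquad h\partial_xU_kc|_{x=0}=J_1\big(e^{iv\rho_k/h}\check c(v')\big),$$
where $J$ and $J_1$ are elliptic Fourier integral operators with the same phase $\tau(s+\phi)|_{x=0}$.

Let $\gamma=J^*g$, where $g$ is the Neumann trace of $u$, cut off near the base point. By (3.2), $\|\gamma\|_2^2\lesssim m_B$.

*Step 1: $\gamma$ is a sum of exponentials in $v$.* Put $h_1=h^{1-\varepsilon/4}$. On $|\rho|\le2h^\varepsilon$, the function $\mathsf A$ varies on scales $\gtrsim h^{1-\varepsilon/2}\gg h_1$. Its zeros are at least that far apart.

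Let $\psi$ be a bump function in this region, adapted to an interval of length $O(h_1)$ and vanishing at every $\rho_k$. For $x\ge0$ we have $\zeta\le E$. So the Airy asymptotics show that $(\psi/\mathsf A)\,e^{-i(s+\phi)/\hbar}G$ is polynomially bounded, and negligible for $x\gg h^\varepsilon$. Each frequency derivative of it costs at most $h_1^{-1}\ll h^{-1}$.

Let $f$ be microlocalized near the base point. By integration by parts, $\mathcal G(\psi/\mathsf A)(hD_v)f$ is negligible outside a small neighbourhood of $x=w=0$. It solves the equation up to negligible terms. Green's formula against $u$ therefore gives $\langle g,J\psi(hD_v)f\rangle=O(h^\infty)$. Thus $\psi(hD_v)\gamma$ is negligible near the base point.

Let $\chi_k(\rho)=\chi((\rho-\rho_k)/h_1)$, with $\chi=1$ near $0$. Apply the conclusion to pieces of $1-\sum\chi_k$ and to $(\rho-\rho_k)\chi_k/h_1$. Near the base point, on $|\rho|\le h^\varepsilon/2$, we obtain
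$$\gamma=\sum_ke^{iv\rho_k/h}\gamma_k(v')+O(h^\infty).$$
The $\chi_k$ have disjoint supports, so $\sum\|\gamma_k\|_2^2\lesssim m_B$.

*Step 2: matching the trace.* The operator $\mathcal Q=J^*J_1$ is pseudodifferential and elliptic. We have
$$\mathcal Q(e^{iv\rho_k/h}\check c)=e^{iv\rho_k/h}\mathcal Q_k(v)\check c,$$
where $\mathcal Q_k(v)$ is uniformly elliptic in $v'$. Take $\check c_k=\mathcal Q_k(0)^{-1}\gamma_k$ microlocally, and put $u'=u-\sum U_kc_k$.

Step 1 applies to $u'$. Its coefficients $\gamma_k$ are negligible, as one sees by evaluating at $v=0$. At the boundary, $-R$ is an elliptic multiple of $\rho$, up to flat terms. So the Neumann trace $g'$ of $u'$ is negligible where $|R|\le ch^\varepsilon$.

*Step 3: propagation.* Extend $u'$ by zero to $x<0$. Then $Pu'=-hg'\otimes\delta_{x=0}+O(h^\infty)$. Along bicharacteristics, $\dot x=2\xi$ and $\dot\xi\le-c/2$. A bicharacteristic starting where $x+|R|\le4h^{2\varepsilon}$ therefore reaches $x<0$ while $|R|=O(h^{2\varepsilon})$.

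Ellipticity and interior propagation of singularities, with symbols losing $h^{-C\varepsilon}$ per derivative, show that $u'$ is negligible in the stated region. ∎

It remains to prove that $(c_k)\mapsto\sum U_kc_k$ has norm $\lessapprox h^{-\beta}$ into $\|\cdot\|_B$.

## 5. Kernel estimates

Split the sum dyadically into pieces $E_k\sim\theta^2$, where $h^{1/3}\lesssim\theta\lesssim h^{\varepsilon/2}$. Since $E_k$ is proportional to $\tau^{-2/3}$, any smooth $\varphi$ satisfies
$$\tau\,\partial_\tau^2\big[\tau\varphi(E_k)\big]=-\tfrac29E_k\varphi'(E_k)+\tfrac49E_k^2\varphi''(E_k).\tag{5.1}$$
Subscripts $1,2$ will denote evaluation at the two arguments of a kernel.

### 5.1 The lowest modes

There are $\lessapprox1$ modes with $\theta\le h^{1/3-2\varepsilon}$, so we treat them one at a time. Each is negligible unless $x\lessapprox h^{2/3}$. There the Airy factors and $\exp(i(\phi-\phi|_{x=0})/\hbar)$ are amplitudes losing $h^{-C\varepsilon}$ per derivative in $(\eta,\tau)$.

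Consider $U_kU_k^*$ at $z$-separation $T\ge h^{1-C\varepsilon}$. Its kernel is negligible for $|w_1-w_2|\gg T$. By (4.1), stationary phase in $\eta$ gains $(h/T)^{n/2}$, and the critical value has $E$-derivative of size $T$. By (5.1), van der Corput's lemma in $\tau$ gains a further $(h^{1/3}/T)^{1/2}$.

The prefactor is $O(h^{1-d-2/3})$. So we obtain the pointwise bounds in (2.7) and, with $\alpha=1$, in (2.6). The $L^2$ bounds follow by fixing $x,z$ and using $L^2$-boundedness of Fourier integral operators. The required estimates follow as in Lemma 2.

### 5.2 Decomposition near the caustic

Assume from now on that $\theta\ge h^{1/3-2\varepsilon}$. We may restrict to $x\lesssim\theta^2$ and $|b|\lesssim\theta$. Put
$$\sigma_0=\max(h^{1/3-\varepsilon},\theta^2).$$
Split the $b$-integral into the piece $|b|\lesssim\sigma=\sigma_0$ and dyadic pieces $|b|\sim\sigma>\sigma_0$. Then
$$\theta^2\le\sigma\lesssim\theta,\qquad\mu:=\sigma^3/h\ge h^{-3\varepsilon}.$$
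Since $|\mathrm{Ai}'(-\omega_k)|\sim h^{-1/6}\theta^{1/2}$, it suffices to bound
$$Vc=h^{-d/2}\theta^{-1/2}\sum_k\int e^{i(s+\Psi(X,b,E_k,\eta))/\hbar}\,a\,\chi(b/\sigma)\,\chi_1(E_k/\theta^2)\,c_k(\eta,\tau)\,db\,d\eta\,d\tau .$$
Here $a$ is $a_0+ba_1$ times fixed cutoffs.

We use the Airy–Poisson formula from [ILP3]:
$$\sum_k\varphi(\omega_k)=\frac1{2\pi}\sum_{N\in\mathbb Z}\int e^{-iN\mathsf L(\omega)}\mathsf L'(\omega)\varphi(\omega)\,d\omega .$$
The function $\mathsf L$ is smooth and increasing, and $\mathsf L(\omega)=\frac43\omega^{3/2}+\frac\pi2+O(\omega^{-3/2})$ in the symbol sense. Put $\Lambda(E)=\hbar\mathsf L(\hbar^{-2/3}E)$, so that $\Lambda'\sim\theta$ and $\Lambda''\sim1/\theta$. Then
$$VV^*=\sum_NW^N,\qquad W^N=V^\circ e^{-iN\Lambda/\hbar}V^{\circ*},$$
where
$$V^\circ f=h^{-(d+1)/2}\int e^{i(s+\Psi)/\hbar}a\,\chi(b/\sigma)\,\chi_2(E/\theta^2,\tau)\,f(E,\eta,\tau)\,db\,dE\,d\eta\,d\tau$$
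and $\chi_2$ is a cutoff with uniform bounds. The kernel of $W^N_\tau$ is $Ch^{-d}$ times an integral over $(b_1,b_2,E,\eta)$ with phase $\Phi_N/\hbar$, where
$$\Phi_N=\Psi_1-\Psi_2-N\Lambda(E).$$

Integrate by parts in $\eta$, $E$ and $\tau$, using (4.1). Each integration gains at least $h/(\sigma\theta^2)\lesssim1/\mu$. The kernel of $W^N$ is therefore negligible unless
$$|w_1-w_2|\lesssim|z_1-z_2|+\sigma\sim|N|\theta+\sigma.\tag{5.2}$$
The same holds at fixed $\tau$, without the condition on $s$.

The mixed Hessian $\partial_X\partial_{b,E,\eta}\Psi$ is invertible. Hence
$$\mathcal Ff=h^{-d/2}\int e^{i\Psi/\hbar}a\,f(b,E,\eta)\,db\,dE\,d\eta$$
is bounded on $L^2$, and so $\|V^\circ\|^2_{2\to2}\lesssim\sigma$. By Lemma 6 and one integration by parts in $b$, we also have $\|PV^\circ\|_{2\to2}\lesssim h\sigma^{-1/2}$. Lemma 2 with $L=\sigma$ now shows that $V^\circ$ has norm $\lessapprox h^{-\beta}$.

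If $|I|\lesssim\theta$, then by (5.2) only $O(1)$ values of $N$ contribute to $1_IVV^*1_I$. Thus, in each of our target norms,
$$\|1_IV\|\lesssim\|V^\circ\|\qquad(|I|\lesssim\theta).\tag{5.3}$$

Now let $W=1_{I_1}VV^*1_{I_2}$ for a Whitney pair of size $T\ge C_0\theta$, with $C_0$ large. Only $|N|\sim T/\theta$ contribute, so
$$\|W_\tau\|_{2\to2}\lesssim T\sigma/\theta.\tag{5.4}$$

**Lemma 8.** *(i) If $T\ge C_0\theta^2/\sigma$, then*
$$\|W\|_{1\to\infty}\lessapprox h^{-1}D_T\,\theta/\sigma,\qquad\|W_\tau\|_{1\to\infty}\lessapprox D_T\,T/\theta .$$
*(ii) If $T\le C_0\theta^2/\sigma$, then $W_\tau=\sum_\alpha W_{\tau,\alpha}$, summed over dyadic $\mu^{-1/2}\le\alpha\lesssim1$, with*
$$\|W_{\tau,\alpha}\|_{1\to\infty}\lessapprox\alpha^{-1}(h\sigma)^{-1/2}(hT)^{-n/2},\qquad\|W_{\tau,\alpha}\|_{2\to2}\lesssim\alpha T\sigma/\theta .$$

*Proof.* **Integration in $\eta$.** The part of $\Psi_1-\Psi_2$ that depends on $\eta$ is
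$$T\Big[\frac{\phi_1-\phi_2}T-\frac{b_1x_1}Te_1+\frac{b_2x_2}Te_2\Big].$$
The bracket is bounded in $C^\infty$ and has a definite $\eta$-Hessian, by (4.1). Points $X_1,X_2$ for which it has no critical point near the support contribute negligibly. For the others, stationary phase gives a factor $(h/T)^{n/2}$ and the critical value
$$\Theta=f(E)+b_1Z_1(E)-b_2Z_2(E)-\tfrac13(b_1^3-b_2^3)+\mathcal R.\tag{5.5}$$
Here $f=O_{C^\infty}(T)$, $|f'|\sim T$, and $Z_i=E+O_{C^\infty}(\theta^2)$. The remainder $\mathcal R$ is $T^{-1}$ times a quadratic form in $(b_1x_1,b_2x_2)$ with smooth coefficients. Its size is $O(\sigma^2\theta^4/T)=O(\theta\sigma^3)$.

By integration by parts in $b_i$, we may restrict to $|Z_i|\lesssim\sigma^2$. This confines $E$ to an interval of length $O(\sigma^2)$, independent of $N$. On this region $\partial_E(\Theta-N\Lambda)$ varies by $O(\sigma+T\sigma^2/\theta^2)$, while increasing $N$ by one changes it by about $\theta$. So the number of non-negligible values of $N$ is
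$$O(1+T\sigma^2/\theta^3).\tag{5.6}$$

**Proof of (i).** Suppose first that $\sigma>\sigma_0$. Stationary phase in $b_1,b_2$ gives a factor $h/\sigma$. It leaves an amplitude of bounded variation in $E$, and a phase $\varphi(E)$ with $|\varphi'|\sim T$ and $|\varphi''|\lesssim1/\sigma\ll T/\theta^2$.

For $W$, use the sum over $k$. By (5.1), van der Corput's lemma in $\tau$ gives the factor $(h/(\theta^2T))^{1/2}$. There are $O(\theta^3/h)$ modes, so the kernel is bounded by a constant times
$$h^{-d}\theta^{-1}\Big(\frac hT\Big)^{n/2}\frac h\sigma\Big(\frac h{\theta^2T}\Big)^{1/2}\frac{\theta^3}h=h^{-1}D_T\frac\theta\sigma .$$

For $W_\tau$, use the sum over $N$. Since $|N\Lambda''|\sim T/\theta^2$, van der Corput's lemma in $E$ bounds each term by $CD_T\theta/\sigma$. Multiplying by (5.6) gives at most $CD_TT/\theta$.

If $\sigma=\sigma_0$, then $\sigma=h^{1/3-\varepsilon}$, because $T\le1$. Apply the same arguments with $b_1,b_2$ fixed. Integrating over them gives $\sigma^2\lessapprox h/\sigma$.

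**The decomposition in (ii).** Put $\tilde b_i=b_i/\sigma$ and measure $E$ in units of $\sigma^2$. Modulo affine functions, $\sigma^{-3}(\Theta-N\Lambda)$ is then bounded in $C^\infty$. Its Hessian is
$$\begin{pmatrix}-2\tilde b_1&0&1\\0&2\tilde b_2&-1\\1&-1&\mathsf c\end{pmatrix}+O(\theta),\qquad\mathsf c=-\sigma N\Lambda''(E)=O(1).$$
This matrix has rank at least two, uniformly. Its determinant is
$$\mathcal D=2\tilde b_1-2\tilde b_2-4\mathsf c\,\tilde b_1\tilde b_2+\theta\mathcal D_1.\tag{5.7}$$
By (5.5), $\mathcal D_1$ is smooth with uniform bounds in $\tilde b_i$, $E/\theta^2$, $x_i/\theta^2$ and $(z_i,y_i)/T$.

Put $\alpha_0=h^{-\varepsilon}\mu^{-1/2}$. Tile the relevant part of $X$-space by cells of side $\theta\alpha_0$, and choose a representative pair of points for each pair of cells. A bar will denote evaluation at that pair. Then $|\mathcal D-\bar{\mathcal D}|\lesssim\alpha_0$.

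In the integral for each $W^N_\tau$, insert a smooth dyadic partition into the regions $|\bar{\mathcal D}|\sim\alpha$. The last piece is $|\bar{\mathcal D}|\lesssim\alpha$ with $\alpha=C\alpha_0$, for a large $C$. Summing over $|N|\sim T/\theta$ defines $W_{\tau,\alpha}$.

**The pointwise bound in (ii).** The new cutoffs do not depend on $\eta$, and they do not affect the integrations by parts that gave (5.6). So only $O(1)$ values of $N$ contribute.

After a finite partition and a rotation, apply stationary phase in two of the three rescaled variables, with large parameter $\mu$. This is legitimate because $\mu\alpha^2\ge h^{-2\varepsilon}$. It gives a factor $\mu^{-1}$ and a one-dimensional integral whose phase has second derivative comparable to $\mathcal D$.

For the last piece, this integral is $O(1)\lessapprox\mu^{-1/2}\alpha^{-1}$. For the others, Lemma 1 with $m=2$ covers the support by $O(\alpha^{-1/2})$ intervals. On each, $|\mathcal D|\sim\alpha$ and the amplitude has bounded variation. Van der Corput's lemma again gives the total bound $\mu^{-1/2}\alpha^{-1}$. Thus the kernel is
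$$\lessapprox h^{-d}(h/T)^{n/2}\sigma^4\mu^{-3/2}\alpha^{-1}=\alpha^{-1}(h\sigma)^{-1/2}(hT)^{-n/2}.$$

**The $L^2$ bound in (ii).** It suffices to bound each $N$-term by $C\alpha\sigma$. We may insert a further cutoff to the set
$$|\nabla_{b_1,b_2,E,\eta}\bar\Phi_N|\le C\theta\alpha_0.\tag{5.8}$$
Indeed, the Hessian of $\Phi_N$ is $O(1/\sigma)$, so all cutoffs are smooth on the scale $\sigma\theta\alpha_0$. Outside (5.8), each integration by parts gains $h/(\sigma\theta^2\alpha_0^2)\lesssim h^{2\varepsilon}$.

The operator now has the form
$$\sum_{Q_1,Q_2}1_{Q_1}\mathcal F\mathcal M_{Q_1,Q_2}\mathcal F^*1_{Q_2},$$
summed over pairs of cells. For each $(E,\eta)$, the operator $\mathcal M_{Q_1,Q_2}$ acts in $b$ by a bounded kernel. Since $\sum_Q\|\mathcal F^*1_QF\|_2^2\lesssim\|F\|_2^2$, it suffices to apply Schur's test in the variables $(Q,b)$, with $(E,\eta)$ fixed.

Fix also $(Q_1,b_1)$. The equations $\partial_{b_2,E,\eta}\Phi_N=0$ define a curve $X_2(b_2)$, with $|dX_2/db_2|\lesssim1$. From $\zeta_2=b_2^2$ we also get $|dx_2/db_2|\lesssim\theta$. By (5.8), $Q_2$ is one of the $O(1)$ cells near $X_2(b_2)$. Along the curve, (5.7) gives
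$$d\mathcal D/d\tilde b_2=-(2+4\mathsf c\tilde b_1)+O(\theta).$$
If $|2+4\mathsf c\tilde b_1|$ is small, then $|\tilde b_1|\gtrsim1$ and $|\mathcal D|\gtrsim1$. Otherwise $\mathcal D$ is monotone, with derivative bounded away from zero. In both cases the set of $b_2$ with $|\mathcal D|\lesssim\alpha$ has measure $O(\alpha\sigma)$. The other Schur bound is symmetric. ∎

## 6. End of the proof of Proposition 3

We must show that $V$ has norm $\lessapprox h^{-\beta}$. In cases (A) and (C), by (2.5) and (5.3), it suffices to bound the operators $W$ above.

### Case (A)

In regime (i), Lemma 8 and (5.4) give (2.6) with parameter $\sigma/\theta$. In regime (ii),
$$(h\sigma)^{-1/2}(hT)^{-n/2}=D_T(T/\sigma)^{1/2}\lesssim D_T\,\theta/\sigma .$$
After integration in $\tau$, each piece therefore satisfies (2.6) with parameter $\alpha\sigma/\theta$. Hence
$$\|W\|_{r'\to r}\lessapprox h^{-2\beta}T^{2/r-2/q}.$$
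By (5.2), $W$ only links nearby cubes of side $T$. This is the required bound.

### Case (B)

It suffices to bound $V$ in $L^5(\mathfrak m)$, uniformly over measures $\mathfrak m$ obtained from $d\tilde t$ by choosing one point at each time. Such a measure gives mass $O(\sigma)$ to each set $\{|w-w_0|\le\sigma\}$. Write $\|\cdot\|_{(j)}$ for the operator norm into $L^j(\mathfrak m)$. We have
$$\|V^\circ\|_{(4)}^2\lessapprox h^{-3/2},\qquad\|V^\circ\|_{(\infty)}^2\lesssim h^{-2}\sigma,\qquad\|V^\circ\|_{(2)}^2\lesssim h^{-2}\sigma^2 .$$
The first bound is Lemma 2. The second is Plancherel's theorem in the dual variables $b,\zeta$. The third follows from the second, (5.2) with $N=0$, and Schur's test. Interpolation gives $\|V^\circ\|^2_{(6)}\lessapprox h^{-5/3}\sigma^{1/3}$.

By (5.3), an interval $I$ of length $T\gtrsim\theta$ satisfies
$$\|1_IV\|_{(j)}^2\lesssim(T/\theta)^{2/j}\|V^\circ\|^2_{(j)}.$$
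In particular $\|V\|_{(4)}\lessapprox h^{-3/4}\theta^{-1/4}$. Also $\|1_IV\|_{(6)}^2\lessapprox h^{-5/3}\theta^{1/3}$ when $T\lesssim\theta^2/\sigma$.

For larger Whitney pairs, interpolate the $L^2(\mathfrak m)$ bound with Lemma 8(i):
$$\|W\|_{L^{6/5}(\mathfrak m)\to L^6(\mathfrak m)}\lessapprox\Big(\frac{T\sigma^2}{\theta h^2}\Big)^{1/3}\Big(\frac{\theta}{\sigma h^{3/2}T^{1/2}}\Big)^{2/3}=h^{-5/3}\theta^{1/3}.$$
By the Whitney decomposition, $\|V\|_{(6)}\lessapprox h^{-5/6}\theta^{1/6}$. Hölder's inequality now gives
$$\|V\|_{(5)}^5\le\|V\|_{(4)}^2\|V\|_{(6)}^3\lessapprox h^{-4}.$$

### Case (C) with $\theta\ge h^{1/6}$

In regime (i), $D_TT/\theta\le h^{-2/3}(hT)^{-n/2}$, so (2.7) holds. In regime (ii), $(h\sigma)^{-1/2}=h^{-2/3}\mu^{-1/6}$. Interpolation gives
$$\|W_{\tau,\alpha}\|_{r'\to r}\lessapprox h^{-2\beta}\mu^{-p/3}\alpha^{(n-4/3)p}\lesssim h^{-2\beta},$$
since $n\ge1$ and $\alpha\ge\mu^{-1/2}$.

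### Case (C) with $\theta\le h^{1/6}$

Now $\sigma_0=h^{1/3-\varepsilon}$ and $\theta^2\le h^\varepsilon\sigma$.

Suppose first that $\sigma=\sigma_0$. After the $\eta$-integration, only $O(\sigma^2\theta/h)$ modes contribute at a given pair of points. Estimating the rest trivially bounds the kernel of $W_\tau$ by $C\sigma^4h^{-2}(hT)^{-n/2}$. So (2.7) holds.

Let $\sigma>\sigma_0$ and fix $\tau$. By stationary phase in $b$, the operator $V_\tau$ is a sum of two terms
$$h^{-n/2}(\theta\sigma)^{-1/2}\sum_k\int e^{i\Phi(X,E_k,\eta)/\hbar}\,\tilde a\,c_k(\eta)\,d\eta,\qquad\Phi=\phi\pm\tfrac23\zeta^{3/2}.$$
The amplitude $\tilde a$ is smooth in $X,E/\theta^2,\eta,\zeta/\sigma^2$ and supported where $\zeta\sim\sigma^2$. Split $c=\sum c_\varkappa$ according to a tiling of $(E,\eta)$-space by cells $\varkappa$. These have side $(h\sigma)^{1/2}$ in $E$ and $(h/\sigma)^{1/2}$ in $\eta$. We claim that, for each of the two terms,
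$$\|V_\tau c\|_r\lessapprox\mu^{p/6}\Big(\sum_\varkappa\|V_\tau c_\varkappa\|_r^2\Big)^{1/2}.\tag{6.1}$$

We pass from caps of size $\alpha$ to caps of size $\alpha'\ge h^\varepsilon\alpha$, in $O(1/\varepsilon)$ steps. At each step we multiply by smooth cutoffs to small balls and remove a common phase. The remaining phase has nearly constant gradient, so integration by parts localizes the Fourier supports. We then apply (2.2) and sum over the balls by Minkowski's inequality.

*Stage 1: cubes in $\eta$, from size $1$ to size $\sigma$.* Fix $x$ and an $\alpha$-cube with centre $\eta_0$. Use balls in $(z,y)$ of radius $L=h^{1-\varepsilon}/\alpha'^2$. Since $\alpha'\ge\sigma$, we have $\alpha L\le\alpha'^2$ and $\theta^2L\ll\sigma^2$.

Let $X_0$ be the centre of a ball, and define $E_*(\eta)$ by $\zeta(X_0,E_*(\eta),\eta)=0$. Put $\Xi(\eta)=\nabla'\phi(X_0,E_*(\eta),\eta)$. On the support over this ball we have $E=E_*(\eta)+O(\sigma^2)$ and $\nabla'\zeta^{3/2}=O(\sigma\theta^2)$. Hence
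$$\nabla'\big[\Phi(X,E,\eta)-\phi(X,E_*(\eta_0),\eta_0)\big]=\Xi(\eta)-\Xi(\eta_0)+O(\alpha'^2).$$
The error and the amplitude are smooth on the scale $L$, and $L\alpha'^2/h=h^{-\varepsilon}$. The map $\Xi$ parametrizes a small perturbation of the paraboloid $\nu=-|\eta|^2/2$. So (2.2) applies with $k=n$. It has no power loss, since $np\le2/r$.

Once $\eta$ lies in a $\sigma$-cube, $X$ determines $E$ up to $O(\sigma^2)$. Splitting $E$ into intervals of length $\sigma^2$ therefore produces pieces with boundedly overlapping supports.

*Stage 2: all variables.* Let $(E_0,\eta_0)$ be the centre of one piece, and write $E=E_0+\sigma^2\tilde E$ and $\eta=\eta_0+\sigma\tilde\eta$. Use the coordinates
$$\tilde x=\zeta(X,E_0,\eta_0)/\sigma^2,\qquad\tilde y=(\partial_\eta\phi(X,E_0,\eta_0)-y_0)/\sigma^2,\qquad\tilde z=(z-z_0)/\sigma .$$
We work on unit cubes in these coordinates, and afterwards sum over $(y_0,z_0)$. By Taylor's formula, modulo functions of $X$ alone or of $(E,\eta)$ alone,
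$$\tilde\Phi:=\sigma^{-3}\Phi=\tilde y\cdot\tilde\eta+\tilde z\big(c_1\tilde E+\tfrac12\mathsf H\tilde\eta\cdot\tilde\eta\big)\pm\tfrac23(\tilde x+\tilde E)^{3/2}+O_{C^\infty}(h^\varepsilon).$$
Here $c_1<0$ and $\mathsf H$ is negative definite, by (4.1). As $\omega=(\tilde E,\tilde\eta)$ varies, the gradient of the main term traces the paraboloid
$$\tilde\nu=c_1(\tilde\xi^2-\tilde x)+\tfrac12\mathsf H\tilde\eta\cdot\tilde\eta,$$
which has definite second fundamental form.

On an $\alpha$-cap with centre $\omega_0$, use the coordinates $(\partial_\omega\tilde\Phi(\cdot,\omega_0),\tilde z)$. In them, $\tilde\Phi(\cdot,\omega)-\tilde\Phi(\cdot,\omega_0)$ is linear up to $O_{C^\infty}(\alpha^2)$. On balls of radius $h^{2\varepsilon}$ its gradient is therefore constant up to $O(\alpha'^2)$.

So (2.2) applies with $k=n+1$, as long as $\alpha'\ge h^{-2\varepsilon}\mu^{-1/2}$. Cauchy–Schwarz covers the remaining range, down to $\mu^{-1/2}$. Since $(n+1)p-2/r=p/3$, the total loss is $\lessapprox\mu^{p/6}$. This proves (6.1).

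*One cell.* Insert in $V_\tau$ a smooth cutoff adapted to $\varkappa$, and call the result $V_\varkappa$. It involves $O((h\sigma)^{1/2}\theta/h)$ modes.

On an interval of length $O(\theta)$, the kernel of $V_\varkappa V_\varkappa^*$ is trivially $O((h\sigma)^{-1/2}(h\sigma)^{-n/2})$. Its $L^2$ norm there is $O(\sigma)$, by (5.3).

On a Whitney pair of size $T\ge C_0\theta$, the $\eta$-Hessian of the phase is definite and of size $T$, because $\partial_\eta^2\zeta^{3/2}=O(\sigma)$. Stationary phase on the cell bounds the kernel by $C(h\sigma)^{-1/2}(hT)^{-n/2}$. The $L^2$ norm is $O(T)$.

Interpolating, and using $np<2/r$, we get $\|V_\varkappa\|^2_{2\to r}\lesssim(h\sigma)^{-p}h^{-np}$. With (6.1),
$$\|V_\tau\|^2_{2\to r}\lessapprox\mu^{p/3}(h\sigma)^{-p}h^{-np}=h^{-(n+4/3)p}=h^{-2\beta}.$$

This proves Proposition 3, and with it Theorems 1 and 2. ∎

## 7. Proof of Corollary 3

Put $h=1/\lambda$. Choose $(q_0,r_0)$ in the range of Theorem 1 with $(1/q,1/r)=\vartheta\,(1/q_0,1/r_0)$ and $\vartheta<1$.

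The proof of Theorem 1 is local. It uses only smooth bounds for the geometry on unit balls. Its negligible errors are controlled by the norm of $\langle t\rangle^{-1}u$ in $L^2(\mathbb R\times\text{unit ball})$, and these norms are square summable over the balls. The theorem therefore holds uniformly for the dilations of $M$ by $1/T$, with $h\le T\le1$. So on time intervals of length $T$, the loss at $(q_0,r_0)$ is only $(T/h)^\varepsilon$.

Consider the operator with kernel $\chi(h\sqrt{-\Delta})^2\cos((t_1-t_2)\sqrt{-\Delta})$, restricted to a Whitney pair of time intervals of small size $T$. Its norm from $L^{q_0'}L^{r_0'}$ to $L^{q_0}L^{r_0}$ exceeds the scale-invariant bound by at most $C(T/h)^{2\varepsilon}$. Its norm from $L^1$ to $L^\infty$ is $O(h^{-d}(h/T)^{1/4})$, by [ILLP, Theorem 1.1] and the interior dispersive estimate.

For small $\varepsilon$, interpolation gives the scale-invariant bound at $(q,r)$ times $(h/T)^c$ with $c>0$. This sums over dyadic $T\ge h$. Separations below $h$ are handled by Bernstein's inequality. The $TT^*$ argument concludes the proof. ∎

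## References

[BD] J. Bourgain, C. Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[BG] J. Bourgain, L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[BHS] D. Beltran, J. Hickman, C. Sogge, *Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds*, Anal. PDE 13 (2020).

[Bl] M. Blair, *Strichartz and localized energy estimates for the wave equation in strictly concave domains*, Amer. J. Math. 139 (2017).

[BSS] M. Blair, H. Smith, C. Sogge, *Strichartz estimates for the wave equation on manifolds with boundary*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009).

[GL] P. Gérard, É. Leichtnam, *Ergodic properties of eigenfunctions for the Dirichlet problem*, Duke Math. J. 71 (1993).

[I1] O. Ivanovici, *Counterexamples to Strichartz estimates for the wave equation in domains*, Math. Ann. 347 (2010).

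[I2] O. Ivanovici, *Counterexamples to the Strichartz inequalities for the wave equation in general domains with boundary*, J. Eur. Math. Soc. 14 (2012).

[ILLP] O. Ivanovici, R. Lascar, G. Lebeau, F. Planchon, *Dispersion for the wave equation inside strictly convex domains II: the general case*, Ann. PDE 9 (2023).

[ILP1] O. Ivanovici, G. Lebeau, F. Planchon, *Dispersion for the wave equation inside strictly convex domains I: the Friedlander model case*, Ann. of Math. 180 (2014).

[ILP2] O. Ivanovici, G. Lebeau, F. Planchon, *Strichartz estimates for the wave equation on a 2D model convex domain*, J. Differential Equations 300 (2021).

[ILP3] O. Ivanovici, G. Lebeau, F. Planchon, *New counterexamples to Strichartz estimates for the wave equation on a 2D model convex domain*, J. Éc. polytech. Math. 8 (2021).

[IS] O. Ivanovici, D. Sánchez Sanz, *Dispersion for the wave equation with Neumann boundary condition inside general strictly convex domains*, arXiv:2609.40114.

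[KTZ] H. Koch, D. Tataru, M. Zworski, *Semiclassical $L^p$ estimates*, Ann. Henri Poincaré 8 (2007).

[PS] M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[SS] H. Smith, C. Sogge, *On the $L^p$ norm of spectral clusters for compact manifolds with boundary*, Acta Math. 198 (2007).
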